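\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.35cm]{geometry}
\usepackage{enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Li}{\mathcal L_\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cat}{{}^\frown}
\title{The sharp threshold for Kalton's property $Q$ in $\mathcal L_\infty$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
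We prove that an infinite-dimensional $\mathcal L_{\infty,\lambda}$-space
with Kalton's property $Q$ exists if and only if $\lambda>2$, and that the
infimum of the possible concentration constants is $\lambda/(\lambda-2)$.
For $\eta$-admissible limits this gives the optimal range $\eta<1/2$ and the
optimal constant $1/(1-2\eta)$, where Su\'arez de la Fuente had obtained
property $Q$ for $\eta<(3-\sqrt5)/4$. Every infinite-dimensional
$\mathcal L_{\infty,2}$-space contains a coarse copy of every separable
metric space, and below the constant $2$ the copy can also be taken uniform.
At the threshold there is a Bourgain--Pisier space which contains $c_0$
coarsely but does not contain its unit ball uniformly. Thus coarse
embeddability between Banach spaces does not imply uniform embeddability.
As an application, $2$ is also the threshold for the unit ball of a separable
$\Li$-space to be a uniform retract of the bidual ball.
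\end{abstract}
\tableofcontents

\section{Introduction}

Property $Q$ is the invariant with which Kalton \cite{K07} separated $c_0$
from the reflexive spaces in the coarse and uniform categories. Let $[\N]^k$
be the set of increasing $k$-tuples of positive integers. It becomes a
connected graph when distinct tuples $\bar n,\bar m$ are declared adjacent if
\[
 n_1\le m_1\le n_2\le m_2\le\cdots\le n_k\le m_k,
\]
or if this holds with their roles exchanged. For a Banach space $X$, let
$Q_X\in[0,\infty]$ be the infimum of the constants $C$ such that, for all $k$
and all Lipschitz maps $f:[\N]^k\to X$, there is an infinite $M\subset\N$ with
\[
 \diam f([M]^k)\le C\Lip(f).
\]
The space has \emph{property $Q$} if $Q_X<\infty$. Kalton showed that
reflexive spaces have this property, and that a space which has it contains
neither a coarse copy of $c_0$ nor a uniform copy of $B_{c_0}$.

Recall that $X$ is an $\mathcal L_{\infty,\lambda}$-space if each of its
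finite-dimensional subspaces lies in a subspace $\lambda$-isomorphic to some
$\ell_\infty^n$. We write $\lambda(X)$ for the infimum of these $\lambda$.
Bourgain and Delbaen \cite{BD} and Bourgain and Pisier \cite{BP} showed that
such spaces can avoid $c_0$ linearly, however close $\lambda$ is to $1$.
The first infinite-dimensional $\Li$-spaces with property $Q$ were found recently by
Su\'arez de la Fuente \cite{SF}. He proved that every limit $S$ of
finite-dimensional $\eta$-admissible embeddings satisfies
\[
 Q_S\le\frac1{1-6\eta+4\eta^2}\qquad\text{when}\qquad
 0<\eta<\frac{3-\sqrt5}4,
\]
and he deduced property $Q$ for the corresponding Bourgain--Pisier spaces.
That construction produces the constants $\lambda>1/\eta$, so his examples
cover $\lambda>3+\sqrt5$.

One may ask whether all $\lambda>1$ are possible, as in the linear theory.
They are not, and we determine exactly what happens for each $\lambda$.

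\begin{theorem}\label{thm:main}
Let $X$ be an infinite-dimensional $\Li$-space and let $\lambda=\lambda(X)$.
\begin{enumerate}[label=(\alph*)]
\item If $\lambda>2$, then $Q_X\ge\lambda/(\lambda-2)$. For every $\lambda>2$
there is a separable $X$ with $\lambda(X)=\lambda$ and
$Q_X=\lambda/(\lambda-2)$.
\item If $\lambda\le2$, then $X$ fails property $Q$, and every separable
metric space embeds coarsely into $X$.
\item If $\lambda<2$, then every separable metric space admits a map into $X$
which is both a coarse and a uniform embedding. On the other hand, there is
a separable $X$ with $\lambda(X)=2$ into which $B_{c_0}$ does not embed
uniformly.
\end{enumerate}
In particular, an infinite-dimensional $\mathcal L_{\infty,\lambda}$-space
with property $Q$ exists if and only if $\lambda>2$.
\end{theorem}

The extremal examples are Bourgain--Pisier spaces. Let $Y_\eta(X)$ be the one
built over a separable space $X$ with parameter $\eta$, as in
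Section~\ref{sec:BP}. The main theorem of \cite{SF} takes the following
final form.

\begin{theorem}\label{thm:BP}
If $0<\eta<1/2$, every $\eta$-admissible limit $S$ satisfies
$Q_S\le1/(1-2\eta)$, and this bound is attained. In the same range,
\[
 Q_{Y_\eta(X)}\le Q_X+\frac{2(Q_X+1)}{1-2\eta}
\]
for every separable $X$. If $1/2\le\eta<1$, no space $Y_\eta(X)$ has
property $Q$.
\end{theorem}

Universal spaces without a linear copy of $c_0$ were known before, notably
Lipschitz-free spaces \cite{K04,Sa,CL}. What is new in
Theorem~\ref{thm:main} is that a local condition forces universality. It
applies, for instance, to every Bourgain--Delbaen space with parameter
$\lambda<2$.

We now describe the two mechanisms. For the upper bound we keep the scheme of
\cite{SF}: metric types, a tree of centres, and a comparison of interlaced
branches. There the admissibility inequality is used twice, for separation
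and for gain, and the losses multiply. We use it once, in the form
\[
 \Phi(y)+\Phi(z)\ge\|y-z\|+2(1-\eta)\inf\Phi
\]
for a metric type $\Phi$. This leaves the gain $1-2\eta$. At $\eta=1/2$ we
recover a gain over long blocks of coordinates, provided that the map has
small oscillation.

The lower bound rests on a doubling operation. To a map $g:B_{c_0}\to X$ we
add, at each point, a centre of the nearby values of $g$. This multiplies the
oscillation $\Lambda$ by $\lambda$. If the centres are chosen to point
outwards, the amplitude $R$ more than doubles:
\[
 \Lambda_{j+1}=\lambda\Lambda_j,\qquad R_{j+1}=2R_j+\tfrac12\Lambda_j .
\]
The ratio $R_j/\Lambda_j$ is unbounded precisely when $\lambda\le2$. Iterated
centres are classical in the study of uniform retracts with uniformly normal
structure \cite[Theorem~1.26]{BL}. Our main task is to control their
direction in an arbitrary $\Li$-space.

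The critical space bears on the following problem; see
\cite[Problem~12]{R23}.
\begin{quote}
\emph{Are coarse and uniform embeddability equivalent for Banach spaces?}
\end{quote}
Kalton \cite{K12} separated coarse from uniform \emph{homeomorphism}, and
Rosendal \cite{R17,R23} obtained partial results on passing from uniform to
coarse embeddings. Both implications are listed as open in \cite{D}.
Parts (b) and (c) refute one of them.

\begin{corollary}
There is a separable Banach space into which $c_0$ embeds coarsely but not
uniformly.
\end{corollary}

We do not address the converse implication. We also do not decide whether our
spaces with property $Q$ embed coarsely into reflexive spaces.

Section~\ref{sec:prelim} fixes the notation for trees.
Sections~\ref{sec:BP} and~\ref{sec:branches} treat admissible limits.
Sections~\ref{sec:doubling} and~\ref{sec:sections} develop the doubling
construction, and Section~\ref{sec:main} proves the two theorems.
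Section~\ref{sec:retracts} gives the application to retracts.

\section{Preliminaries: embeddings, trees and iterated limits}\label{sec:prelim}

\noindent\textbf{Notation and conventions.}
Banach spaces are real. For $L\subset\N$, the space $c_0(L)$ consists of the
vectors of $c_0$ supported in $L$. For a map $h$ from a metric space $(Z,d)$
into a Banach space, put
\[
 \omega_h(t)=\sup\{\|h(z)-h(z')\|:d(z,z')\le t\}.
\]
The map is a \emph{coarse embedding} if $\omega_h$ is finite and
$\inf\{\|h(z)-h(z')\|:d(z,z')\ge t\}\to\infty$ as $t\to\infty$. It is a
\emph{uniform embedding} if it is uniformly continuous and this infimum is
positive for every $t>0$.

Aharoni's theorem \cite{A}, applied to a truncated metric, gives an absolute
constant $\alpha>0$ with the following property. For every separable $(Z,d)$
and $t>0$ there is $\Theta:Z\to B_{c_0}$ with
\begin{equation}\label{eq:aharoni}
 \alpha\min\{1,d(z,z')/t\}\le\|\Theta z-\Theta z'\|\le\min\{1,d(z,z')/t\}.
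\end{equation}
We call $\Theta$ an \emph{Aharoni map at scale $t$}.

\medskip\noindent\textbf{Iterated limits.}
Let $I$ be a set with an ultrafilter, and write $\lim_i$ for the limit along
it. For tuples in $I^k$ put
\[
 \lim_{\bar\imath}=\lim_{i_1}\cdots\lim_{i_k},\qquad
 \lim_{\bar\imath\,\wr\,\bar\jmath}=\lim_{i_1}\lim_{j_1}\cdots\lim_{i_k}\lim_{j_k}.
\]
The first of these is the limit along an ultrafilter on $I^k$. On $\N$ we
always use a free ultrafilter.

\begin{lemma}\label{lem:extract}
If $\varphi:\N^k\to\mathbb R$ is bounded and $\lim_{\bar n}\varphi(\bar n)<t$,
then $\varphi<t$ on $[M]^k$ for some infinite $M$.
\end{lemma}
\begin{proof}
Choose the elements of $M$ in increasing order, preserving this condition:
for each increasing tuple $s$ of at most $k$ chosen elements, the iterated
limit of $\varphi(s,\cdot)$ in the remaining variables is less than $t$.
At each step, finitely many sets of the ultrafilter have to be met.
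\end{proof}

\begin{definition}
A \emph{tree of height $k$ over $I$} is a bounded family $(v_s)$ in a Banach
space, indexed by the tuples $s$ from $I$ of length $|s|\le k$. Its
\emph{steps} are the numbers $\beta_s=\lim_i\|v_{s\cat i}-v_s\|$, $|s|<k$.
It has \emph{gains} $\gamma=(\gamma_s)_{|s|<k}$, a bounded real family, if
\[
 \lim_i\|y-v_{s\cat i}\|\ge\|y-v_s\|+\gamma_s\qquad\text{for all $y$ and all $|s|<k$}.
\]
For any such family we write
$\Sigma\gamma=\sum_{j=0}^{k-1}\lim_{\bar\imath\in I^j}\gamma_{\bar\imath}$.
\end{definition}

The triangle inequality gives
\begin{equation}\label{eq:radius}
 \lim_{\bar\imath}\|v_{\bar\imath}-v_\varnothing\|\le\Sigma\beta .
\end{equation}

\begin{lemma}[Two branches]\label{lem:two}
If two trees $(v_s)$, $(w_s)$ of height $k$ over $I$ have gains $\gamma$ and
$\gamma'$, then
\[
 \lim_{\bar\imath\,\wr\,\bar\jmath}\|v_{\bar\imath}-w_{\bar\jmath}\|
 \ge\|v_\varnothing-w_\varnothing\|+\Sigma\gamma+\Sigma\gamma'.
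\]
\end{lemma}
\begin{proof}
For $|s|=|t|<k$ we have
\[
 \lim_i\lim_j\|v_{s\cat i}-w_{t\cat j}\|
 \ge\lim_i\|v_{s\cat i}-w_t\|+\gamma'_t
 \ge\|v_s-w_t\|+\gamma_s+\gamma'_t .
\]
Apply this $k$ times, beginning with the innermost pair of limits.
\end{proof}

\section{Analysis of admissible limits}\label{sec:BP}

\subsection{The Bourgain--Pisier construction}
Let $0<\eta<1$. An inclusion $E\subset F$ is \emph{$\eta$-admissible} if $F$
can be identified isometrically with
\[
 (B\oplus_1E)/\{(t,-ut):t\in T\},
\]
with $E$ in its canonical position, for some $T\subset B$ and some operator
$u:T\to E$ with $\|u\|\le\eta$. The canonical contraction $\bar u:B\to F$
extends $u$, and
\begin{equation}\label{eq:pushout}
 \|x\|=\inf\{\|b\|+\|e\|:x=\bar ub+e,\ e\in E\},\qquad
 \bar ub\in E\ \Longrightarrow\ \|\bar ub\|\le\eta\|b\|.
\end{equation}
Compositions of $\eta$-admissible inclusions are $\eta$-admissible, and so is
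$E/X\subset F/X$ for a closed subspace $X\subset E$ \cite{BP,LA}.
An \emph{$\eta$-admissible limit} is a Banach space $S=\overline{\bigcup E_N}$,
where the $E_N$ are finite-dimensional and each $E_N\subset E_{N+1}$ is
$\eta$-admissible.

We recall the construction of \cite{BP} in order to fix its constants. Let
$(d_n)_{n\ge0}$ be dense in a Banach space $X$, possibly $X=\{0\}$, and let
$\eps_n\downarrow0$. Start with $\mathcal E_0=X$ and $G_0=\{0\}$. Given a
finite-dimensional $G_n\subset\mathcal E_n$, put $H=G_n+\mathbb Rd_n$. Choose
$m>\dim H$, a subspace $T\subset\ell_\infty^m$ and a linear bijection
$u:T\to H$ with
\[
 \eta(1+\eps_n)^{-1}\|t\|\le\|ut\|\le\eta\|t\|.
\]
Let $\mathcal E_{n+1}\supset\mathcal E_n$ be the resulting admissible
extension, with $B=\ell_\infty^m$, and put
$G_{n+1}=\bar u(\ell_\infty^m)\supset H$. Since
\[
 \|b\|\ge\|\bar ub\|=\inf_{t\in T}\bigl(\|b-t\|+\|ut\|\bigr)\ge\eta(1+\eps_n)^{-1}\|b\|,
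\]
the space $G_{n+1}$ is $(1+\eps_n)/\eta$-isomorphic to $\ell_\infty^m$.

Let $Y_\eta(X)$ be the completion of $\bigcup\mathcal E_n$. It is separable
and infinite-dimensional. As $\mathcal E_n=G_n+X$ and $d_n\in G_{n+1}$, the
union of the $G_n$ is dense. Any finite-dimensional subspace is therefore
carried into $G_n$, for large $n$, by an automorphism close to the identity.
Hence
\begin{equation}\label{eq:lambdaY}
 \lambda(Y_\eta(X))\le1/\eta .
\end{equation}
The quotient $Y_\eta(X)/X$ is the $\eta$-admissible limit of the spaces
$\mathcal E_n/X$. In particular, $Y_\eta:=Y_\eta(\{0\})$ is itself an
$\eta$-admissible limit.

\subsection{Centres and gates}
Let $S=\overline{\bigcup E_N}$ be an $\eta$-admissible limit. Part (i) of the
next lemma is the admissibility inequality of Bourgain and Pisier.

\begin{lemma}\label{lem:adm}
Let $x\in S$, $y,z\in E_N$ and $d=\dist(x,E_N)$.
\begin{enumerate}[label=(\roman*)]
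\item $\|x-y\|+\|x-z\|\ge\|y-z\|+2(1-\eta)d$.
\item There is $w\in E_N$ with $\|y-w\|+\|w-x\|=\|y-x\|$ and
$\|w-x\|\le\frac{1+\eta}{1-\eta}\,d$.
\end{enumerate}
\end{lemma}
\begin{proof}
By continuity and the compactness of balls in $E_N$, we may assume that
$x\in E_M$ for some $M>N$. Apply \eqref{eq:pushout} to $E_N\subset E_M$, and
note that $d=\inf\{\|b\|:x-\bar ub\in E_N\}$.

(i) Write $x-y=\bar ub+e$ and $x-z=\bar ub'+e'$. Then $\bar u(b-b')\in E_N$,
so $\|y-z\|\le\eta(\|b\|+\|b'\|)+\|e\|+\|e'\|$. Use $\|b\|,\|b'\|\ge d$ and
take the infimum over both representations.

(ii) Write $x-y=\bar ub+e$ with $\|b\|+\|e\|\le\|x-y\|+\eps$. Choose $b'$ with
$x-\bar ub'\in E_N$ and $\|b'\|\le d+\eps$. From
$x-y=\bar ub'+\bar u(b-b')+e$ we get
\[
 \|b\|+\|e\|-\eps\le\|b'\|+\eta(\|b\|+\|b'\|)+\|e\|.
\]
Thus $(1-\eta)\|b\|\le(1+\eta)(d+\eps)+\eps$. Let $w$ be a cluster point of
the vectors $y+e$ as $\eps\to0$.
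\end{proof}

\begin{lemma}\label{lem:types}
Let $\Phi(y)=\lim_i\|y-x_i\|$ be the metric type of a bounded family in $S$,
and let $\eps>0$.
\begin{enumerate}[label=(\roman*)]
\item There is $v\in S$, called a \emph{centre}, such that
\[
 \Phi(y)\ge\|y-v\|+(1-2\eta)\Phi(v)-\eps\qquad(y\in S).
\]
\item If $\eta=1/2$ and $a\in\bigcup E_N$, there is $w\in S$, called a
\emph{gate from $a$}, such that
\[
 \Phi(a)=\|a-w\|+\Phi(w),\qquad
 \Phi(y)\ge\|y-w\|-\tfrac23\Phi(w)-\eps\qquad(y\in S).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\rho=\inf\Phi$ and $\rho_N=\lim_i\dist(x_i,E_N)$. Best approximants to
the $x_i$ in $E_N$ have a norm limit along the ultrafilter. Hence
$\rho_N=\min_{E_N}\Phi$, and $\rho_N\downarrow\rho$. Lemma~\ref{lem:adm}(i)
and density now give
\begin{equation}\label{eq:type}
 \Phi(y)+\Phi(z)\ge\|y-z\|+2(1-\eta)\rho\qquad(y,z\in S).
\end{equation}
For (i), take any $v$ with $\Phi(v)\le\rho+\eps/2$ and put $z=v$.

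For (ii), choose $N$ with $a\in E_N$ and $\rho_N\le\rho+\eps$. Let $w_i$ be
given by Lemma~\ref{lem:adm}(ii) for $x=x_i$ and $y=a$, and let $w=\lim_iw_i$.
Then $\Phi(a)=\|a-w\|+\Phi(w)$ and $\Phi(w)\le3(\rho+\eps)$. Put $z=w$ in
\eqref{eq:type}.
\end{proof}

Suppose that $\eta\le1/2$ and that $f:[\N]^k\to S$ is Lipschitz. It is
bounded, because the graph has finite diameter. Extend it by zero to $\N^k$
and put $v_{\bar n}=f(\bar n)$. By downward induction on $|s|$, let $v_s$ be a
centre for the type of $(v_{s\cat n})_n$. Taking $y=0$ in
Lemma~\ref{lem:types}(i) shows that this family is bounded. Following
\cite{SF}, we call it the \emph{tree of centres}. If $\beta$ denotes its
steps, it has gains
\begin{equation}\label{eq:gains}
 \gamma_s=(1-2\eta)\beta_s-\eps .
\end{equation}

\section{Concentration up to the critical parameter}\label{sec:branches}

\subsection{The range $\eta<1/2$}
\begin{theorem}\label{thm:sub}
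If $0<\eta<1/2$, every $\eta$-admissible limit satisfies $Q_S\le1/(1-2\eta)$.
\end{theorem}
\begin{proof}
Let $f:[\N]^k\to S$ have Lipschitz constant $\ell$. We may assume $\ell>0$,
since otherwise $f$ is constant. Apply Lemma~\ref{lem:two} to two copies of
the tree of centres. Interlaced tuples are adjacent, so \eqref{eq:gains} gives
\[
 \ell\ge2(1-2\eta)\Sigma\beta-2k\eps .
\]
By \eqref{eq:radius} and Lemma~\ref{lem:extract}, there is an infinite $M$
such that $f([M]^k)$ lies within $\Sigma\beta+\eps$ of $v_\varnothing$. Hence
\[
 \diam f([M]^k)\le\frac{\ell+2k\eps}{1-2\eta}+2\eps .
\]
Since $\eps$ may be chosen after $k$ and $f$, the theorem follows.
\end{proof}

\subsection{The value $\eta=1/2$}
Let $k=Kp$, and divide each $k$-tuple into $K$ consecutive blocks of length
$p$. We call $\bar n,\bar m\in[\N]^k$ \emph{block-interlaced} if their blocks
satisfy $\bar n^1<\bar m^1<\cdots<\bar n^K<\bar m^K$.

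\begin{proposition}[A two-scale estimate]\label{prop:twoscale}
Let $S$ be a $\frac12$-admissible limit and let $f:[\N]^{Kp}\to S$ be
$\ell$-Lipschitz. Suppose that $\|f(\bar n)-f(\bar m)\|\le\Lambda$ for all
block-interlaced pairs. Then for every $\delta>0$ there is an infinite $M$ with
\[
 \diam f([M]^{Kp})\le6\Lambda+12K\ell+\delta .
\]
\end{proposition}
\begin{proof}
Let $(v_s)$ be the tree of centres, which now has gains $-\eps$. For a node
$s$ whose length is a multiple of $p$ and less than $k$, put
\[
 \Psi_s(y)=\lim_{\bar n\in\N^p}\|y-v_{s\cat\bar n}\|.
\]

\textbf{Step 1: two estimates for a block.}
The gains give $\Psi_s(y)\ge\|y-v_s\|-p\eps$. Since $\Psi_s$ is $1$-Lipschitz,
\begin{equation}\label{eq:nearmin}
 \Psi_s(v_s)\le2\Psi_s(y)+p\eps\qquad(y\in S).
\end{equation}
Next let $\bar n,\bar m\in[\N]^p$ satisfy $\max s<n_1<m_1<\cdots<n_p<m_p$.
Apply Lemma~\ref{lem:two} to the subtrees rooted at $s\cat\bar n$ and
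$s\cat\bar m$. The leaves that are compared are adjacent in the graph if $s$
is increasing, and otherwise $f$ vanishes on both. Therefore
\begin{equation}\label{eq:smooth}
 \lim_{\bar n\,\wr\,\bar m}\|v_{s\cat\bar n}-v_{s\cat\bar m}\|\le\ell+2k\eps .
\end{equation}

\textbf{Step 2: the gain of a block.}
Fix $a\in\bigcup E_N$. Define a tree $(w_t)$ of height $p$ as follows. Its
leaves are $w_{\bar n}=v_{s\cat\bar n}$, and each other $w_t$ is a gate from
$a$ for the type of $(w_{t\cat n})_n$. The gate identity shows that this
family is bounded. If $\beta'$ denotes its steps, the same identity and
\eqref{eq:radius} give
\[
 \Psi_s(a)=\|a-w_\varnothing\|+\Sigma\beta',\qquad
 \Psi_s(w_\varnothing)\le\Sigma\beta'.
\]
This tree has gains $-\frac23\beta'_t-\eps$. Compare it with
$(v_{s\cat t})_{|t|\le p}$, which has the same leaves. Lemma~\ref{lem:two} and
\eqref{eq:smooth} yield
\[
 \|w_\varnothing-v_s\|\le\tfrac23\Sigma\beta'+\ell+4k\eps .
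\]
Consequently, by \eqref{eq:nearmin} with $y=w_\varnothing$,
\begin{align*}
 \Psi_s(a)&\ge\|a-v_s\|+\tfrac13\Sigma\beta'-\ell-4k\eps\\
 &\ge\|a-v_s\|+\tfrac16\Psi_s(v_s)-\ell-5k\eps .
\end{align*}
By density, $\Psi_s(a)$ satisfies this last bound for every $a\in S$.

\textbf{Step 3: the tree of blocks.}
The vectors $v_s$ with $|s|$ a multiple of $p$ form a tree of height $K$ over
$\N^p$, with steps $\beta^*_s=\Psi_s(v_s)$. By Step 2 it has gains
$\frac16\beta_s^*-\ell-5k\eps$. Lemma~\ref{lem:two} for two copies of this tree
compares block-interlaced tuples, so
\[
 \Sigma\beta^*\le3\Lambda+6K(\ell+5k\eps).
\]
Take $\eps$ small and conclude by \eqref{eq:radius} and
Lemma~\ref{lem:extract}.
\end{proof}

\begin{theorem}\label{thm:critical}
If $S$ is a $\frac12$-admissible limit and $F:B_{c_0}\to S$ is uniformly
continuous, then
\[
 \inf\{\|F(x)-F(y)\|:\|x-y\|=1\}=0 .
\]
\end{theorem}
\begin{proof}
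For $k=Kp$ define $\xi:[\N]^k\to B_{c_0}$ by
$\xi(\bar n)_t=\frac1k\#\{i:n_i\ge t\}$. The distance
$\|\xi(\bar n)-\xi(\bar m)\|$ is at most $1/k$ for adjacent tuples and at most
$1/K$ for block-interlaced tuples. It equals $1$ when $n_k<m_1$. By
Proposition~\ref{prop:twoscale} applied to $F\circ\xi$, the infimum is at most
\[
 6\,\omega_F(1/K)+12K\,\omega_F(1/(Kp)).
\]
Let $p\to\infty$, and then $K\to\infty$.
\end{proof}

\section{Doubling and smoothing}\label{sec:doubling}

We use two coordinatewise maps from $B_{c_0}$ into its finitely supported
part. The first is
\[
 (\tau_rx)_n=\operatorname{sign}(x_n)(|x_n|-r)^+ .
\]
It is $1$-Lipschitz. The second, $\pi_r$, rounds each coordinate towards zero
to a multiple of $r$. It preserves the relation $\|x-y\|\le r$. Both maps move
points by at most $r$. A map on $B_{c_0}$ is \emph{of finite type} if, for
each $n$, it takes finitely many values on the vectors supported in
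$\{1,\dots,n\}$. Every map which factors through $\pi_r$ is of finite type.

Let $D\subset B_{c_0}$ be a set of finitely supported vectors with
$\tau_r(D)\subset D$. For $x\in D$ put
\[
 N_r(x)=\{\tau_ry:y\in D,\ \|y-x\|\le r\}.
\]
This set contains $\tau_rx$, has diameter at most $2r$, and lies within $2r$
of $x$. Moreover, \emph{its elements are supported in $\supp x$}. This feature
of $\tau_r$ was recently exploited, for a different purpose, by Sar\i\ \cite{Sa}.

\begin{lemma}[Doubling]\label{lem:double}
Let $g,v:D\to X$ satisfy $\|v(x)-g(y)\|\le\rho$ for all $x\in D$ and
$y\in N_r(x)$. Then $g'=v+g\circ\tau_r$ satisfies $\omega_{g'}(r)\le2\rho$.
\end{lemma}
\begin{proof}
If $\|x-y\|\le r$, then $\tau_ry\in N_r(x)$ and $\tau_rx\in N_r(y)$, while
\[
 g'(x)-g'(y)=\bigl(v(x)-g(\tau_ry)\bigr)-\bigl(v(y)-g(\tau_rx)\bigr).\qedhere
\]
\end{proof}

\begin{lemma}[Smoothing]\label{lem:smooth}
If $\lambda(X)<2$, there is a constant $C_X$ with the following property.
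For each $h:B_{c_0}\to X$ of finite type with $\omega_h(r)\le\gamma$, there is
a uniformly continuous $\tilde h:B_{c_0}\to X$ with
$\sup_x\|\tilde h(x)-h(x)\|\le C_X\gamma$.
\end{lemma}
\begin{proof}
Fix $\lambda(X)/2<\theta<1$. Every finite subset of $\ell_\infty^n$ lies in a
ball whose radius is half its diameter. So for each nonempty finite
$F\subset X$ we can fix a point $z(F)\in X$ within $\theta\diam F$ of all
points of $F$.

Let $D$ be the finitely supported part of $B_{c_0}$, and put $h_0=h|_D$ and
$r_j=2^{-j}r$. Define
\[
 h_{j+1}(x)=\tfrac12\Bigl(z\bigl(h_j(N_{r_{j+1}}(x))\bigr)+h_j(\tau_{r_{j+1}}x)\Bigr).
\]
By induction the sets $h_j(N_{r_{j+1}}(x))$ are finite and each $h_j$ is of
finite type. Lemma~\ref{lem:double} gives $\omega_{h_j}(r_j)\le\theta^j\gamma$,
and therefore $\|h_{j+1}(x)-h_j(x)\|\le2\theta^j\gamma$. The uniform limit
$\tilde h$ lies within $2\theta^j\gamma/(1-\theta)$ of $h_j$ for every $j$.
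Hence it is uniformly continuous. Its continuous extension to $B_{c_0}$ works
with $C_X=1+2/(1-\theta)$.
\end{proof}

\section{Approximate sections over the ball of $c_0$}\label{sec:sections}

In this section $X$ is any infinite-dimensional $\Li$-space and
$\lambda=\lambda(X)$.

\subsection{The lattice setting}
Embed $X$ canonically into $C(\Omega)$, where $\Omega=(B_{X^*},w^*)$. Put
$\mathcal M=C(\Omega)^*$ and $\mathcal C=C(\Omega)^{**}$, so that
$X^{**}\subset\mathcal C$. The space $\mathcal C$ is a Dedekind complete
Banach lattice with unit $\mathbf1$, and it contains $C(\Omega)$ as a
sublattice. We write $\mu(f)$ for the pairing of $\mu\in\mathcal M$ with
$f\in\mathcal C$. Measures act order continuously on $\mathcal C$. Thus
$\nu(\sup_i|f_i|)\le\sum_i\nu(|f_i|)$ for $\nu\in\mathcal M_+$ and bounded
countable families.

For each finite-dimensional $F\subset X$ and $\eps>0$, the injectivity of
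$\ell_\infty^n$ gives an operator $C(\Omega)\to X$ of norm at most
$\lambda+\eps$ which fixes $F$. A weak$^*$ operator limit of the adjoints is
an operator
\[
 A:X^*\to\mathcal M,\qquad\|A\|\le\lambda,\qquad(A\phi)|_X=\phi .
\]
Define $U:\mathcal M\to\mathcal M$ by $U\mu=A(\mu|_X)$. Then $P=U^*$ is a
projection of $\mathcal C$ onto $X^{**}$, with $\|P\|\le\lambda$ and
$\langle Pf,\phi\rangle=(A\phi)(f)$.

Every bounded operator on an $AL$-space has a modulus of the same norm
\cite[Theorem~IV.1.5]{Sch}. Hence $|Pf|\le|U|^*|f|$. For $\nu\in\mathcal M_+$
put $\widehat\nu=\sum_{j\ge0}(2\lambda)^{-j}|U|^j\nu$. Then
$\nu\le\widehat\nu$, $\|\widehat\nu\|\le2\|\nu\|$, and
\begin{equation}\label{eq:adapted}
 \widehat\nu(|U|^*f)\le2\lambda\,\widehat\nu(f)\qquad(f\in\mathcal C_+).
\end{equation}

\begin{lemma}\label{lem:approx}
Let $z\in X^{**}$ and $y_1,\dots,y_n\in X$ satisfy $\|z-y_i\|<\rho$ for all $i$.
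For every $\nu\in\mathcal M_+$ and $\eps>0$ there is $v\in X$ with
$\|v-y_i\|\le\rho$ for all $i$ and $\nu(|v-z|)\le\eps$.
\end{lemma}
\begin{proof}
By the principle of local reflexivity, $z$ lies in the weak$^*$ closure of the
convex set $\{v\in X:\max_i\|v-y_i\|\le\rho\}$. So it lies in its closure for
the Mackey topology of the pair $(\mathcal C,\mathcal M)$. The seminorm
$\nu(|f|)=\sup_{|\mu|\le\nu}\mu(f)$ is continuous for that topology, because
order intervals of $\mathcal M$ are weakly compact.
\end{proof}

The sharp constant comes from an essential version of $\|P\|$. Let $\kappa$
be the infimum of the numbers $b>0$ for which some $\nu\in\mathcal M_+$
satisfies
\begin{equation}\label{eq:kappa}
 \|Pf\|\le b\|f\|+\nu(|f|)\qquad(f\in\mathcal C).
\end{equation}
Clearly $\kappa\le\lambda$. Also $\kappa\ge1$. Otherwise $X$ would be a closed
subspace of some $L_1(\nu)$ consisting of bounded functions, and such
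subspaces are finite-dimensional by Grothendieck's theorem
\cite[Theorem~5.2]{Ru}.

\begin{lemma}\label{lem:system}
For $0<a<\kappa$ there are $\phi_n\in B_{X^*}$ and $w_n\in\mathcal C$ such that
$(A\phi_n)(w_n)=a$ and $\sum_{i\le n}|w_i|\le\mathbf1$ for all $n$.
\end{lemma}
\begin{proof}
Fix $a<a'<\kappa$. Inequality \eqref{eq:kappa} fails for $b=a'$ and every
$\nu$. Use this recursively with
$\nu=2^n\lambda(a'-a)^{-1}\sum_{i<n}|A\phi_i|$. We obtain a unit vector
$f_n\in\mathcal C$ and $\phi_n\in B_{X^*}$ with
$\lambda\ge(A\phi_n)(f_n)>a'+\nu(|f_n|)$. In particular,
\[
 |A\phi_i|(|f_n|)\le2^{-n}(a'-a)\qquad(i<n).
\]
Put $u_n=\sup_{l>n}|f_l|$ and $w_n=(f_n-u_n)^+-(f_n+u_n)^-$. Then
$|w_n|=u_{n-1}-u_n$, so the partial sums of $\sum|w_n|$ are at most
$\mathbf1$. Moreover $|f_n-w_n|\le u_n$ and $|A\phi_n|(u_n)\le a'-a$. Hence
$(A\phi_n)(w_n)\ge a$, and rescaling $\phi_n$ gives equality.
\end{proof}

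\subsection{The main construction}
\begin{proposition}\label{prop:section}
Let $0<a<\kappa$ and let $(\phi_m)$ be given by Lemma~\ref{lem:system}. Let
$\gamma>2(\kappa-2)^+$, $\delta>0$ and $p\in\N$, and let $L\subset\N$ be
infinite. Then there are an infinite set $L'\subset L\setminus\{1,\dots,p\}$,
a number $r>0$ and a map $h:B_{c_0(L')}\to(\lambda+2)B_X$ of finite type such
that $\omega_h(r)\le\gamma$ and
\begin{equation}\label{eq:section}
 |\phi_m(h(x))-ax_m|\le\delta
 \qquad\bigl(x\in B_{c_0(L')},\ m\in L'\cup\{1,\dots,p\}\bigr).
\end{equation}
\end{proposition}
\begin{proof}
For finitely supported $x$ put
\[
 Wx=\sum_nx_nw_n\in\mathcal C,\qquad \sigma x=PWx\in X^{**}.
\]
Then $\|Wx\|\le\|x\|$ and $\|\sigma x\|\le\lambda\|x\|$. We shall build maps
$g_j$ into $X$ which stay close to multiples of $\sigma$, in the sense of
certain measures, while their relative oscillation decreases.

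\medskip
\textbf{Step 1: constants and measures.}
Choose $b$ with $\max\{\kappa,2\}<b\le\lambda+2$ and $2(b-2)<\gamma$. Put
\[
 \Lambda_j=2(\lambda+1)b^j,\qquad R_0=1,\qquad R_{j+1}=2R_j+\tfrac12\Lambda_j .
\]
Since $b>2$, we have $\Lambda_j/R_j\to2(b-2)$. Fix $J$ with
$\Lambda_J/R_J\le\gamma$. Fix also $\kappa<b'<b$ and a measure $\nu_*$ for
which \eqref{eq:kappa} holds with the constant $b'$.

For $m\ge1$ let $\nu_m=\widehat{|A\phi_m|}$, so that $\|\nu_m\|\le2\lambda$.
Take a free ultrafilter $\mathcal U$ containing $L$, and define the positive
functional $\bar\nu(f)=\lim_{m,\mathcal U}\nu_m(f)$ on $\mathcal C$. Its
restriction to $C(\Omega)$ is a measure $\nu_\infty\in\mathcal M_+$. Put
\[
 \nu_0=(\nu_*+\nu_\infty+\nu_1+\cdots+\nu_p)\widehat{\ }\,.
\]
Every $\nu_m$ with $m\ge0$ satisfies \eqref{eq:adapted}.

Now let $\eps>0$ be small. The constants implicit in $O(\eps)$ will depend
only on $\lambda$, $b$, $J$ and $\|\nu_0\|$. After deleting finitely many
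elements of $L$, we have $\min L>p$ and
\begin{equation}\label{eq:tail}
 \sum_{n\in L}\bigl(\nu_0(|w_n|)+\bar\nu(|w_n|)\bigr)\le\eps .
\end{equation}
Let $\bar w$ be the supremum of the finite partial sums of
$\sum_{n\in L}|w_n|$. Thus $\nu_0(\bar w)\le\eps$.

Put $r_j=2^{-j}\eps$ and $r=r_J$. For $M\subset L$ let
$D(M)=\pi_r(B_{c_0(M)})$, and write $D=D(L)$. The set $D$ is countable, and
$D(M)$ is finite when $M$ is finite. For $x\in D(M)$ and $j\le J$, the set
$N_{r_j}(x)$, formed in $D$, is a finite subset of $D(M)$.

Choose $\eps_x>0$ with $\sum_{x\in D}\eps_x\le\eps$. Call $v\in X$ an
\emph{$x$-approximant} of $z\in X^{**}$ if
\[
 \nu_m(|v-z|)\le\eps_x\qquad(0\le m\le\max\supp x),
\]
where $\max\varnothing=0$. Only finitely many measures occur here, so
Lemma~\ref{lem:approx} applies to their sum.

\medskip
\textbf{Step 2: the maps $g_j$.}
For $0\le j\le J$ we construct $g_j:D\to X$. We measure their errors by
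\[
 G_j^M=\sup_{x\in D(M)}|g_j(x)-R_j\sigma x|,\qquad
 H_j^M=G_j^M+\lambda R_j\eps\mathbf1\qquad(M\subset L).
\]
The induction hypothesis is
\begin{equation}\label{eq:IH}
 \omega_{g_j}(r_j)\le\Lambda_j,\qquad
 \|g_j(x)\|\le(\lambda+2)R_j,\qquad
 \nu_0(G_j^L)=O(\eps).
\end{equation}
Let $g_0(x)$ be an $x$-approximant of $\sigma x$ with norm at most
$\lambda+1$. Then \eqref{eq:IH} holds for $j=0$.

Suppose that $g_j$ is defined and $j<J$. Let $x\in D(M)$, and write
$N(x)=N_{r_{j+1}}(x)$. The points of $N(x)$ lie within $\eps$ of $x$, so
\begin{equation}\label{eq:context}
 |g_j(y)-R_j\sigma x|\le H_j^M\qquad(y\in N(x)).
\end{equation}
Define, in $\mathcal C$,
\begin{gather*}
 z^-=\max_{y\in N(x)}g_j(y)-\tfrac12\Lambda_j\mathbf1,\qquad
 z^+=\min_{y\in N(x)}g_j(y)+\tfrac12\Lambda_j\mathbf1,\\
 t_j(x)=R_j\sigma x+\tfrac12\Lambda_jWx,\qquad
 z_j(x)=\bigl(t_j(x)\vee z^-\bigr)\wedge z^+ .
\end{gather*}
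The term $\frac12\Lambda_jWx$ is what pushes the centre outwards. Since
$\diam N(x)\le r_j$, we have $z^-\le z^+$. Therefore
\[
 \|z_j(x)-g_j(y)\|\le\tfrac12\Lambda_j\qquad(y\in N(x)).
\]
From \eqref{eq:context} and $|Wx|\le\mathbf1$ we get
$z^-\le t_j(x)+H_j^M$ and $z^+\ge t_j(x)-H_j^M$. Hence
\begin{equation}\label{eq:clip}
 |z_j(x)-t_j(x)|\le H_j^M .
\end{equation}
It follows that $|z_j(x)-g_j(y)|\le2H_j^L+\frac12\Lambda_j\bar w$, and the
$\nu_0$-integral of this bound is $O(\eps)$. Now $P$ fixes $g_j(y)$ and
$\nu_*\le\nu_0$. So \eqref{eq:kappa} gives, for small $\eps$,
\[
 \|Pz_j(x)-g_j(y)\|\le\tfrac12b'\Lambda_j+O(\eps)<\tfrac12b\Lambda_j
 \qquad(y\in N(x)).
\]
By Lemma~\ref{lem:approx}, choose an $x$-approximant $v_j(x)$ of $Pz_j(x)$
which lies within $\frac12b\Lambda_j$ of every $g_j(y)$, $y\in N(x)$. Put
\[
 g_{j+1}=v_j+g_j\circ\tau_{r_{j+1}} .
\]

Lemma~\ref{lem:double} gives $\omega_{g_{j+1}}(r_{j+1})\le\Lambda_{j+1}$.
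Also
\[
 \|g_{j+1}(x)\|\le2(\lambda+2)R_j+\tfrac12b\Lambda_j\le(\lambda+2)R_{j+1}.
\]
Since $Pt_j(x)=(R_j+\frac12\Lambda_j)\sigma x$, we have the identity
\[
 g_{j+1}(x)-R_{j+1}\sigma x
 =[v_j(x)-Pz_j(x)]+P[z_j(x)-t_j(x)]+[g_j(\tau_{r_{j+1}}x)-R_j\sigma x].
\]
Together with \eqref{eq:context} and \eqref{eq:clip}, it gives
\begin{equation}\label{eq:rec}
 |g_{j+1}(x)-R_{j+1}\sigma x|\le|v_j(x)-Pz_j(x)|+|U|^*H_j^M+H_j^M
 \qquad(x\in D(M)).
\end{equation}
Take the supremum over $x\in D$ and apply $\nu_0$. By \eqref{eq:adapted},
\[
 \nu_0(G_{j+1}^L)\le\eps+(2\lambda+1)\nu_0(H_j^L)=O(\eps).
\]
This completes the induction. Since $|\sigma x|\le|U|^*\bar w$ for $x\in D$,
we also obtain
\begin{equation}\label{eq:small}
 \nu_0\Bigl(\sup_{x\in D}|g_j(x)|\Bigr)=O(\eps)\qquad(j\le J).
\end{equation}

\medskip
\textbf{Step 3: extraction of $L'$.}
Choose $m_1<m_2<\cdots$ in $L$ recursively so that, with
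$D_i=D(\{m_1,\dots,m_{i-1}\})$,
\begin{enumerate}[label=(\roman*)]
\item $\nu_{m_i}\bigl(\max_{x\in D_i}|g_j(x)|\bigr)
\le\nu_\infty\bigl(\max_{x\in D_i}|g_j(x)|\bigr)+\eps$ for all $j\le J$;
\item $\sum_{l<i}\nu_{m_i}(|w_{m_l}|)\le2\eps$;
\item $\nu_{m_l}(|w_{m_i}|)\le2^{-i}\eps$ for all $l<i$.
\end{enumerate}
The maxima in (i) belong to $C(\Omega)$, so the integers $m_i$ satisfying (i)
form a set of $\mathcal U$. The same is true for (ii), by \eqref{eq:tail}.
Condition (iii) holds for all large $m_i$, because
$\sum_n\nu_{m_l}(|w_n|)<\infty$. So the choice is possible. Let
$L'=\{m_1,m_2,\dots\}$.

\medskip
\textbf{Step 4: the coordinates.}
Fix $m=m_i$. By (i), \eqref{eq:small} and $\nu_\infty\le\nu_0$, the
$\nu_m$-integral of $\max_{D_i}|g_j|$ is $O(\eps)$. By (ii) and
\eqref{eq:adapted}, so is that of $\max_{x\in D_i}|\sigma x|$. Thus
\[
 \nu_m\Bigl(\max_{x\in D_i}|g_j(x)-R_j\sigma x|\Bigr)=O(\eps)\qquad(j\le J).
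\]
Every other $x\in D(L')$ has $\max\supp x\ge m$, so its approximants are
accurate for $\nu_m$. Using \eqref{eq:rec} with $M=L'$ for these $x$, we get
\[
 \nu_m(G_0^{L'})=O(\eps),\qquad
 \nu_m(G_{j+1}^{L'})\le O(\eps)+(2\lambda+1)\nu_m(H_j^{L'}).
\]
Hence $\nu_m(G_J^{L'})=O(\eps)$, uniformly in $m\in L'$.

Let $x\in D(L')$. Since $|A\phi_m|\le\nu_m$, this gives
\[
 |\phi_m(g_J(x))-R_J(A\phi_m)(Wx)|=O(\eps).
\]
By (ii) and (iii), $|(A\phi_m)(Wx)-ax_m|\le3\eps$. For $m\le p$ we have
$x_m=0$ and $|A\phi_m|\le\nu_0$, so $\phi_m(g_J(x))=O(\eps)$ by
\eqref{eq:small}.

Define $h=R_J^{-1}\,g_J\circ\pi_r$ on $B_{c_0(L')}$. It is of finite type, it
takes values in $(\lambda+2)B_X$, and $\omega_h(r)\le\Lambda_J/R_J\le\gamma$.
The left-hand side of \eqref{eq:section} is $O(\eps)$, which is at most
$\delta$ when $\eps$ is small.
\end{proof}

\section{There are $\mathcal L_{\infty,\lambda}$-spaces with property $Q$ exactly when $\lambda>2$}
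\label{sec:main}

We keep the hypotheses and notation of Section~\ref{sec:sections}.

\subsection{The lower bound}
\begin{theorem}\label{thm:lower}
If $\lambda>2$, then $Q_X\ge\lambda/(\lambda-2)$. If $\lambda\le2$, then
$Q_X=\infty$.
\end{theorem}
\begin{proof}
Let $h$ and $r$ be given by Proposition~\ref{prop:section}, and identify
$c_0(L')$ with $c_0$. By \eqref{eq:section},
\begin{equation}\label{eq:expand}
 \|h(x)-h(y)\|\ge a\|x-y\|-2\delta .
\end{equation}
Take an integer $q\ge1/r$ and put $k=3q$. Let $\psi(j)=|j-q|/q-1$, and define
$\xi:[\N]^k\to B_{c_0}$ by
\[
 \xi(\bar n)_t=\psi(\#\{i:n_i\ge t\}).
\]
This map is well defined, since $\psi(0)=0$ and $|\psi|\le1$ on $[0,3q]$.
Adjacent tuples have images at distance at most $1/q$, so
$\Lip(h\circ\xi)\le\gamma$.

If $n_k<m_1$ and $t=n_{2q+1}$, then $\xi(\bar n)_t=\psi(q)=-1$ and
$\xi(\bar m)_t=\psi(3q)=1$. Every $[M]^k$ contains such a pair. Hence
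$Q_X\ge(2a-2\delta)/\gamma$. Let $a\uparrow\kappa$, $\delta\downarrow0$ and
$\gamma\downarrow2(\kappa-2)^+$. We obtain $Q_X=\infty$ if $\kappa\le2$, and
$Q_X\ge\kappa/(\kappa-2)$ otherwise. It remains to recall that
$\kappa\le\lambda$.
\end{proof}

\subsection{Universality}
We add up bounded maps which act at different scales, as in \cite{R17}.
The functionals $\phi_m$ prevent cancellation between the scales.

\begin{theorem}\label{thm:coarse}
If $\lambda\le2$, every separable metric space $(Z,d)$ embeds coarsely into $X$.
\end{theorem}
\begin{proof}
Take $a=1/2$, $L_0=\N$ and $m_0=1$. For $i\ge1$ apply
Proposition~\ref{prop:section} with $\gamma=\delta=2^{-i}/i$, $L=L_{i-1}$ and
$p=m_{i-1}$. Call the results $L_i$, $r_i$ and $h_i$, and put $m_i=\min L_i$.
Then \eqref{eq:section} holds for each $h_i$ and all $m\in\{m_1,m_2,\dots\}$.

Choose pairwise disjoint infinite sets $I_i\subset\{m_l:l\ge i\}$. Let
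$\Theta_i:Z\to B_{c_0(I_i)}$ be an Aharoni map at scale $t_i=i/r_i$. Fix
$z_0\in Z$ and put
\[
 F(z)=\sum_{i\ge1}i\,\bigl(h_i(\Theta_iz)-h_i(\Theta_iz_0)\bigr).
\]
If $d(z,z')\le n$, the $i$th term of $F(z)-F(z')$ has norm at most $2^{-i}$
for $i\ge n$, and at most $2i(\lambda+2)$ for every $i$. So the series
converges and $\omega_F$ is finite.

If $d(z,z')\ge t_i$, then \eqref{eq:aharoni} gives $m\in I_i$ with
$|(\Theta_iz-\Theta_iz')_m|\ge\alpha$. The $m$th coordinate of every other
$\Theta_l$ vanishes. By \eqref{eq:section},
\[
 \|F(z)-F(z')\|\ge|\phi_m(F(z)-F(z'))|\ge\tfrac12\alpha i-2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:strong}
If $\lambda<2$, there are a closed subspace $X_0\subset X$, a bounded operator
$q:X_0\to c_0$ and a bounded uniformly continuous map $s:B_{c_0}\to X_0$ with
$qs(x)=x$. Moreover, every separable metric space admits a map into $X$ which
is both a coarse and a uniform embedding.
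\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:section} with $a=1/2$ and
$\delta+C_X\gamma\le1/8$, and then Lemma~\ref{lem:smooth}. We obtain a bounded
uniformly continuous $\tilde h:B_{c_0(L')}\to X$ with
$|\phi_m(\tilde h(x))-x_m/2|\le1/8$ for $m\in L'$.

The closed span $X_0$ of its range is separable. After shrinking $L'$, we may
assume that $(\phi_m)_{m\in L'}$ converges pointwise on $X_0$ to a functional
$\phi$. Then $|\phi(\tilde h(x))|\le1/8$. Identify $c_0(L')$ with $c_0$ and put
$q=(2(\phi_m-\phi))_{m\in L'}$. Then $\|q\tilde h(x)-x\|\le1/2$. So
$e(x)=2(x-q\tilde h(x))$ is a uniformly continuous self-map of $B_{c_0}$. With
$e^j$ denoting its iterates, put
\[
 s(x)=\sum_{j\ge0}2^{-j}\tilde h(e^j(x)).
\]
This map is bounded and uniformly continuous, and $qs(x)=x$ by telescoping.

Let $(Z,d)$ be separable. For $i\le0$ put $t_i=2^i$. For $i\ge1$ choose $t_i$
so large that $2^i\omega_s(i/t_i)\le2^{-i}$. Take pairwise disjoint infinite
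sets $I_i\subset\N$, $i\in\mathbb Z$, and Aharoni maps
$\Theta_i:Z\to B_{c_0(I_i)}$ at scale $t_i$. Fix $z_0\in Z$ and put
\[
 F(z)=\sum_{i\in\mathbb Z}2^i\bigl(s(\Theta_iz)-s(\Theta_iz_0)\bigr).
\]
Then $\omega_F(t)\le\sum_i2^i\omega_s(t/t_i)$. This sum is finite for every
$t$, and it tends to $0$ with $t$ by dominated convergence. If
$d(z,z')\ge t_i$, disjointness of the supports gives
$\|qF(z)-qF(z')\|\ge\alpha2^i$. Letting $i\to\pm\infty$ proves both assertions
about $F$.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorems~\ref{thm:lower}, \ref{thm:coarse} and~\ref{thm:strong} prove the
assertions about an arbitrary $X$. It remains to give the examples.

Let $\lambda>2$ and $\eta=1/\lambda$. By \eqref{eq:lambdaY} and
Theorem~\ref{thm:sub}, the number $\lambda'=\lambda(Y_\eta)$ is at most
$\lambda$, and $Q_{Y_\eta}\le\lambda/(\lambda-2)$. Theorem~\ref{thm:lower}
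then gives $\lambda'>2$ and
\[
 \frac{\lambda}{\lambda-2}\le\frac{\lambda'}{\lambda'-2}\le Q_{Y_\eta}
 \le\frac{\lambda}{\lambda-2}.
\]
So $\lambda(Y_\eta)=\lambda$ and $Q_{Y_\eta}=\lambda/(\lambda-2)$.

By Theorem~\ref{thm:critical}, $B_{c_0}$ does not embed uniformly into
$Y_{1/2}$. We have $\lambda(Y_{1/2})\le2$ by \eqref{eq:lambdaY}, and
Theorem~\ref{thm:strong} forces equality.

Finally, if $\lambda>2$, then $Y_\eta$ is an
$\mathcal L_{\infty,\lambda}$-space with property $Q$ whenever
$1/\lambda<\eta<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BP}]
The bound for admissible limits is Theorem~\ref{thm:sub}, and we have just
seen that $Y_\eta$ attains it. Failure for $\eta\ge1/2$ follows from
\eqref{eq:lambdaY} and Theorem~\ref{thm:lower}.

For $Y=Y_\eta(X)$ with $\eta<1/2$ and $Q_X<\infty$, we recall the three-space
argument of \cite[Theorem~7.5]{SF}. Take $C>Q_X$ and $C'>1/(1-2\eta)$. Let
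$f:[\N]^k\to Y$ have Lipschitz constant $\ell>0$. Since $Y/X$ is an
$\eta$-admissible limit, there is an infinite $M$ such that the image of
$f([M]^k)$ in $Y/X$ has diameter less than $C'\ell$. Fix $\bar n_0\in[M]^k$,
and choose $g(\bar n)\in X$ within $C'\ell$ of $f(\bar n)-f(\bar n_0)$ for
each $\bar n\in[M]^k$. Then $\Lip(g)\le(1+2C')\ell$. On a further infinite
subset, the image of $f$ has diameter at most $C(1+2C')\ell+2C'\ell$. Let $C$
and $C'$ decrease to their lower bounds.
\end{proof}

\section{An application to uniform retracts}\label{sec:retracts}

In \cite[Section~8]{SF}, Kalton's renorming construction \cite{K13} is used to
produce separable $\Li$-spaces whose unit balls are not uniform retracts of
their bidual balls. We show that $Y_{1/2}$ itself is such a space, and that no
smaller constant is possible. The idea in (b), to extend into the bidual and
then retract, is Kalton's.

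\begin{theorem}\label{thm:retract}
\begin{enumerate}[label=(\alph*)]
\item If $X$ is separable and $\lambda(X)<2$, then $B_X$ is a uniformly
continuous retract of every metric space containing it.
\item For $Y=Y_{1/2}$ there is no uniformly continuous retraction of
$B_{Y^{**}}$ onto $B_Y$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Let $V\subset B_{c_0}$ be nonempty and let $g:V\to B_X$ be uniformly
continuous. Given $0<\gamma<1$, choose $t>0$ with $\omega_g(3t)\le\gamma$, and
put $r=\gamma t$. For each $u\in B_{c_0}$ with $\dist(u,V)<t$, choose
$u'\in V$ with $\|u-u'\|<t$ and put
\[
 h_0(u)=\bigl(1-\dist(u,V)/t\bigr)g(u').
\]
Put $h_0=0$ elsewhere. Then $h=h_0\circ\pi_r$ is of finite type,
$\omega_h(r)\le2\gamma$, and $\|h-g\|\le2\gamma$ on $V$. For small $\gamma$,
Lemma~\ref{lem:smooth} gives a uniformly continuous $F_0:B_{c_0}\to2B_X$ with
$\|F_0-g\|\le1/2$ on $V$.

Repeat this with $2(g-F_0)$ in place of $g$, and so on. The sum
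$\sum_j2^{-j}F_j$ is a uniformly continuous extension of $g$. After composing
with the radial retraction, it takes values in $B_X$.

Now let $Z\supset B_X$ be a metric space. An Aharoni map
$\Theta:B_X\to B_{c_0}$ at scale $2$ is bi-Lipschitz. It extends to a
Lipschitz map $Z\to B_{c_0}$, because $c_0$, and hence its ball, is an
absolute Lipschitz retract \cite[Example~1.5]{BL}. Compose this extension with
the extension of $g=\Theta^{-1}$ constructed above.

(b) Suppose that $\mathcal R:B_{Y^{**}}\to B_Y$ is such a retraction. Apply
Proposition~\ref{prop:section} to $Y$ with $a=1/2$, $\delta=1/8$ and
$0<\gamma\le1/2$. We obtain $h:B_{c_0}\to4B_Y$ with $\omega_h(r)\le\gamma$. By
\eqref{eq:expand}, $\|h(x)-h(y)\|\ge1/4$ whenever $\|x-y\|=1$. In the lattice
$\mathcal C$ put
\[
 H(x)=\inf_{y\in B_{c_0}}\bigl(h(y)+\gamma r^{-1}\|x-y\|\mathbf1\bigr).
\]
This map is Lipschitz. By convexity of the ball,
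$\|h(x)-h(y)\|\le\gamma+\gamma r^{-1}\|x-y\|$, so $\|H(x)-h(x)\|\le\gamma$.
Hence $\|PH(x)-h(x)\|\le2\gamma$, and $PH/5$ takes values in $B_{Y^{**}}$.

The map $F=\mathcal R\circ(PH/5)$ is uniformly continuous and lies within
$\omega_{\mathcal R}(\gamma)$ of $h/5$. Thus
\[
 \|F(x)-F(y)\|\ge\tfrac1{20}-2\omega_{\mathcal R}(\gamma)\qquad(\|x-y\|=1).
\]
For small $\gamma$ this contradicts Theorem~\ref{thm:critical}.
\end{proof}

\begin{corollary}
Every separable Banach space embeds isometrically into a separable space $X$
with $\lambda(X)=2$ whose unit ball is not a uniform retract of $B_{X^{**}}$.
The constant $2$ cannot be lowered.
\end{corollary}
\begin{proof}
Take $X=C[0,1]\oplus_\infty Y_{1/2}$. It contains every separable Banach space
isometrically, and $\lambda(X)\le2$. A uniformly continuous retraction for $X$,
followed by the projection onto $Y_{1/2}$, would contradict
Theorem~\ref{thm:retract}(b). Part (a) shows that $\lambda(X)=2$ and that no
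smaller value is possible.
\end{proof}

\end{document}
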